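\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mA}{\mathscr{A}}
\newcommand{\mV}{\mathfrak{V}}
\newcommand{\W}{\mathscr{WAP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Arens regular Fourier algebras]{A dichotomy for Arens regularity, and infinite groups with an Arens regular Fourier algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
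\keywords{Arens product, extremely non-Arens regular, predual, Fourier algebra, Kunze--Stein property, Burnside group}

\begin{abstract}
Filali and Galindo used orthogonal $\ell_1$-sets to prove that many preduals of von Neumann algebras are extremely non-Arens regular. We give a criterion that needs no orthogonality, and we show that the natural conjecture for Fourier algebras is false. More precisely:
\begin{enumerate}
\item the Fourier algebra of a second countable locally compact group is either Arens regular or isometrically extremely non-Arens regular;
\item free Burnside groups of large odd exponent have the Kunze--Stein property, that is, $\ell^p*\ell^2\subseteq\ell^2$ for every $p<2$;
\item the Fourier algebras of these infinite groups are Arens regular.
\end{enumerate}
The last statement gives a negative answer to the question of whether Arens regularity of $A(G)$ forces $G$ to be finite.
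\end{abstract}
\maketitle

\section{Introduction}

The product of a Banach algebra $\mA$ extends to $\mA^{**}$ in two ways \cite{arens}. If bounded nets $(a_\alpha)$ and $(b_\beta)$ in $\mA$ converge weak$^*$ to $\phi$ and $\psi$, the two Arens products are the iterated weak$^*$ limits
\[
\phi\,\square\,\psi=\lim_\alpha\lim_\beta a_\alpha b_\beta
\qquad\text{and}\qquad
\phi\,\lozenge\,\psi=\lim_\beta\lim_\alpha a_\alpha b_\beta .
\]
When they always agree, $\mA$ is \emph{Arens regular}. For $f\in\mA^*$ and $a\in\mA$, put $\la fa,b\ra=\la f,ab\ra$, and let $\W(\mA)$ be the space of those $f$ for which $a\mapsto fa$ is weakly compact. By Grothendieck's criterion, $f\in\W(\mA)$ exactly when the two iterated limits of $\la f,a_ib_j\ra$ agree for all bounded sequences for which both exist. So $\mA$ is Arens regular if and only if $\W(\mA)=\mA^*$, see \cite{pym}.

Granirer \cite{granirer} introduced \emph{extremely non-Arens regular} (enAr) algebras to describe the opposite situation. We use the strongest version of this notion, due to Filali and Galindo \cite{FG}: $\mA$ is \emph{isometrically enAr} if $\mA^*/\W(\mA)$ contains a linear isometric copy of $\mA^*$.

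The main theorem of \cite{FG}, Theorem 3.15 there, concerns algebras contained in the predual of a von Neumann algebra. It assumes that the two triangles of a product array $(a_\alpha b_\beta)$ are approximated by positive functionals with orthogonal supports and with norms between $K$ and $M$. It then embeds a space $\ell^\infty(\eta)$ in $\mA^*/\W(\mA)$ with distortion at most $M/K$. As a consequence, and extending \cite{granirer,hu,FG2}, the Fourier algebra $A(G)$ of a second countable group is shown there to be isometrically enAr if $G$ is not discrete or has an infinite amenable subgroup.

One would like to conclude that $A(G)$ is enAr for every infinite $G$, as is the case for $L^1(G)$. But even the Arens irregularity of $A(G)$ has remained open. Lau and Wong \cite{LW} proved it for infinite amenable groups. Forrest \cite{forrest} proved it for non-discrete groups and for groups with an infinite amenable subgroup. Lau and \"Ulger \cite[Section 5]{LU} record the remaining case as open in 2026, and relate it to the inclusion $B_r(G)B_r(G)\subseteq A(G)$, where $B_r(G)$ is the reduced Fourier--Stieltjes algebra.

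We settle this problem through a convolution inequality. A group $G$ has the \emph{Kunze--Stein property} if $L^p(G)*L^2(G)\subseteq L^2(G)$ for all $1\le p<2$. Kunze and Stein \cite{KS} found this property in $SL(2,\mathbb R)$, and Cowling \cite{cowling} proved it for connected semisimple Lie groups with finite centre. A discrete group with this property must have bounded exponent, as one sees by testing on cyclic subgroups. To our knowledge, no infinite discrete example was known.

The closest earlier estimates for groups of bounded exponent are Adian's non-amenability theorem \cite{adian}, its uniform version by Osin \cite{osin}, and the product theorem of Coulon and Steenbock \cite{CS}, which follows work of Razborov \cite{razborov} and Safin on free groups. For free groups, Breuillard and Jacob\'e de Naurois \cite{BJ} recently proved that a probability measure with large convolution norm must charge a cyclic coset.

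\section{Outline of the paper}

In Section \ref{s:tri} we replace the orthogonal triangles of \cite{FG} by a condition on a single sequence. For algebras that are ideals in their second duals, this condition follows from Arens irregularity alone. For Fourier algebras the outcome is the following.

\begin{main}\label{A}
If $G$ is a second countable locally compact group, then $A(G)$ is either Arens regular or isometrically enAr.
\end{main}

Most of the paper is devoted to showing that the first alternative occurs for infinite groups. Write $\Gamma^n$ for the subgroup of $\Gamma$ generated by all $n$-th powers.

\begin{main}\label{B}
Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group. There is $n_0$ such that, for every odd $n\ge n_0$, the group $G=\Gamma/\Gamma^n$ has the Kunze--Stein property. That is, for every $1\le p<2$ there is $C_p$ with
\[
\|f*\xi\|_2\le C_p\|f\|_p\|\xi\|_2\qquad (f\in\ell^p(G),\ \xi\in\ell^2(G)).
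\]
\end{main}

These groups are infinite for large odd $n$ \cite{olsh,DG}. When $\Gamma$ is free they are the free Burnside groups $B(m,n)$, $m\ge2$. The integer $n_0$ does not depend on $p$. The range of $p$ is optimal, since $\ell^2(G)$ is never closed under convolution when $G$ is infinite \cite{saeki}.

\begin{main}\label{C}
For the groups $G$ of Theorem \ref{B}, the Fourier algebra $A(G)$ is Arens regular. So are the Herz algebras $A_p(G)$, $1<p<\infty$.
\end{main}

Section \ref{s:KS} gives a criterion for the Kunze--Stein property. Its proof is an induction on scales with square function estimates, in the spirit of decoupling theory \cite{BD}. Section \ref{s:burn} verifies the criterion, using the construction of $\Gamma/\Gamma^n$ due to Delzant and Gromov \cite{DG} and Coulon \cite{C14}. Two further ideas are borrowed. One is to build paths that avoid periodic pieces, which is classical in Burnside theory and is used in \cite{CS}. The other is the region growing argument of Awerbuch and Peleg \cite{AP}. Theorems \ref{A} and \ref{C} are deduced in Section \ref{s:fourier}.

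\section{Triangles without orthogonality}\label{s:tri}

In this section $\mA$ is a Banach algebra whose underlying space is a closed subspace of the predual $\mV_*$ of a von Neumann algebra $\mV$. We need the non-commutative Kadec--Pe\l czy\'nski splitting lemma.

\begin{lemma}[\cite{randri}, see also \cite{PP}]\label{split}
Every bounded sequence in $\mV_*$ has a subsequence of the form $(u_i+x_i)$, where $(u_i)$ converges weakly and the $x_i$ have pairwise orthogonal left supports and pairwise orthogonal right supports.
\end{lemma}

\begin{theorem}\label{seq}
Suppose that $\mA$ contains a bounded sequence $(c_i)$, with no weakly convergent subsequence, such that $\lim_i\la f,c_i\ra$ exists for every $f\in\W(\mA)$. Then $\ell^\infty$ embeds isometrically in $\mA^*/\W(\mA)$. If $\mA$ is separable, it is isometrically enAr.
\end{theorem}

\begin{proof}
We may assume that $c_i=u_i+x_i$ as in Lemma \ref{split} and that $\|x_i\|\to c$. Then $c>0$, since $(c_i)$ does not converge weakly. Polar decomposition gives partial isometries $v_i\in\mV$, with pairwise orthogonal initial projections and pairwise orthogonal final projections, such that $\la v_i,x_j\ra=\delta_{ij}\|x_i\|$. Partition $\mathbb N$ into infinite sets $I_1,J_1,I_2,J_2,\dots$ and put
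\[
Tz=\sum_m z_m\Bigl(\sum_{i\in I_m}v_i-\sum_{j\in J_m}v_j\Bigr)\qquad(z\in\ell^\infty).
\]
The sum converges $\sigma$-weakly and $\|Tz\|=\|z\|_\infty$.

Let $f\in\W(\mA)$, and let $S\in\mV$ be a norm preserving extension of $Tz|_{\mA}-f$. As $i\in I_m$ and $j\in J_m$ tend to infinity, $u_i-u_j\to0$ weakly and $\la f,c_i-c_j\ra\to0$. Hence
\[
\lim\la S,x_i-x_j\ra=\lim\la S,c_i-c_j\ra=\lim\la Tz,c_i-c_j\ra=\lim\la Tz,x_i-x_j\ra=2cz_m .
\]
Since $\|x_i-x_j\|\le 2c+o(1)$, we get $\|S\|\ge|z_m|$ for every $m$. So $z\mapsto Tz|_{\mA}+\W(\mA)$ is an isometry. Finally, the dual of a separable space embeds isometrically in $\ell^\infty$.
\end{proof}

\begin{theorem}\label{dich}
Suppose that all left and right multiplications on $\mA$ are weakly compact, and that $\mA c=\{0\}$ implies $c=0$. Then either $\mA$ is Arens regular or $\ell^\infty$ embeds isometrically in $\mA^*/\W(\mA)$. In the second case, $\mA$ is isometrically enAr if it is separable.
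\end{theorem}

\begin{proof}
Let $(a_i)$ and $(b_j)$ be bounded sequences and $f_0\in\mA^*$ be such that $\la f_0,a_ib_j\ra$ has two different iterated limits. By a diagonal argument we may assume that $a_ib_j\to c_i$ weakly as $j\to\infty$, and that $a_ib_j\to d_j$ weakly as $i\to\infty$. If $f\in\W(\mA)$, the double limit criterion says that every cluster value of $\la f,c_i\ra$ equals every cluster value of $\la f,d_j\ra$. So both sequences converge, and to the same limit.

Suppose that $(c_i)$ and $(d_j)$ have subsequences converging weakly to $c$ and $d$. Then $c-d$ is annihilated by $\W(\mA)$ but not by $f_0$. Now $fa\in\W(\mA)$ for all $f\in\mA^*$ and $a\in\mA$, because $b\mapsto ab$ is weakly compact. Thus $\mA(c-d)=\{0\}$ and $c=d$, a contradiction. So Theorem \ref{seq} applies to $(c_i)$ or to $(d_j)$.
\end{proof}

\begin{remark}
The distortion $M/K$ can also be removed from \cite[Theorem 3.15]{FG} itself, for every cardinal $\eta$. In the notation of the proof given there, keep the number $\nu=\|x_{\alpha_0\beta_2}\|+\|x_{\alpha_2\beta_0}\|\ge2K$ instead of estimating it. The functional $\mathcal T(\mathbf v)-\phi$ takes a value of modulus at least $\nu|z_\xi|-2\eps\|\mathbf v\|_\infty-\eps$ at an element of norm at most $\nu+2\eps$. So the embedding is an isometry.
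\end{remark}

\section{Clusters and the Kunze--Stein property}\label{s:KS}

Let $G$ be a discrete group. For a finite set $V\subseteq G$, let $\|V\|$ be the norm on $\ell^2(G)$ of
\[
T_V\xi(x)=\sum_{w\in V}\xi(xw),
\qquad\text{and put}\quad \Phi(V)=\|V\|^2/|V|\quad(V\neq\varnothing).
\]
The left and right regular representations are equivalent, so $\|V\|$ is also the norm of $\xi\mapsto1_V*\xi$. It is monotone and subadditive in $V$, it is unchanged by inversion and by two-sided translation, and $|V|^{1/2}\le\|V\|\le|V|$. Recall also that a $0$--$1$ matrix with at most $a$ ones in each row and at most $b$ in each column has norm at most $\sqrt{ab}$.

\begin{definition}\label{adm}
A sequence $(B_k)_{k\ge0}$ of finite symmetric subsets of $G$ containing $e$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(H1)] $B_kB_k\subseteq B_{k+1}$ and $\bigcup_kB_k=G$.
\item[(H2)] There is $C$ such that, for every $k$ and every $v\notin B_{k+1}$, there is $P\subseteq G$ for which each of $P$ and $(G\setminus P)v$ meets every translate $yB_k$ in at most $C$ points.
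\item[(H3)] For every $\eps>0$ there is $C_\eps$ such that, for every $k$, each non-empty $V\subseteq B_{k+1}$ has a non-empty subset $V'$ that lies in some $gB_kh$ and satisfies $\Phi(V)\le C_\eps|V|^\eps\Phi(V')$.
\end{enumerate}
\end{definition}

Fix an admissible sequence, and let $\rk w=\min\{k:w\in B_k\}$. A \emph{centre} is a pair $z=(g,h)\in G\times G$. The \emph{cluster} of rank $k$ at $z$ is $B(z,k)=gB_kh$. Centres $z=(g,h)$ and $z'=(g',h')$ are \emph{$k$-close} if $g^{-1}g'$ and $h'h^{-1}$ both lie in $B_k$. In that case
\begin{equation}\label{close}
B(z',k)\subseteq B(z,k+2).
\end{equation}
Two centres that are $k$-close to a third one are $(k+1)$-close.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{meet}
If $|B(z,k)\cap B(z',k)|>2C$, then $z$ and $z'$ are $(k+2)$-close.
\end{lemma}

\begin{proof}
Suppose that $v=g^{-1}g'\notin B_{k+2}$, and take $P$ from (H2) for $v$ and $k+1$. Fix $w_0$ in the intersection. For each $w$ in it, $x=g^{-1}ww_0^{-1}g$ satisfies $x\in B_{k+1}$ and $xv\in vB_{k+1}$. Either $x\in P$ or $xv\in(G\setminus P)v$, so there are at most $2C$ such $x$. The condition on $h'h^{-1}$ follows by taking inverses.
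\end{proof}

\begin{lemma}\label{sep}
Let $S$ be the disjoint union of sets $S_i\subseteq B(z_i,k_i)$, $1\le i\le m$. Suppose that, for $i\ne j$, the centres $z_i$ and $z_j$ are not $(\max\{k_i,k_j\}+1)$-close. Then
\[
\|S\|\le\Bigl(\sum_i\|S_i\|^2\Bigr)^{1/2}+2m\sqrt{C|S|}.
\]
\end{lemma}

\begin{proof}
Write $z_i=(g_i,h_i)$. Fix $i<j$ and let $k=\max\{k_i,k_j\}$. Suppose first that $v=g_i^{-1}g_j\notin B_{k+1}$, and take $P$ from (H2). Declare the row $x$ bad for $i$ if $xg_i\in P$. Otherwise $xg_j\in(G\setminus P)v$, and we declare $x$ bad for $j$. If $y\in xS_i$, then $xg_i\in yh_i^{-1}B_k$. So each column of $T_{S_i}$ has at most $C$ ones in the rows just declared bad for $i$, and likewise for $j$. If instead $h_ih_j^{-1}\notin B_{k+1}$, we do the same with rows and columns interchanged, declaring each column bad for $i$ or for $j$.

Do this for all pairs. Let $I_i$ and $J_i$ be the sets of rows and of columns never declared bad for $i$. The rectangles $I_i\times J_i$ are pairwise disjoint. The entries of the matrices $T_{S_i}$ that lie in a row outside $I_i$ form, taken together, a matrix with at most $Cm^2$ ones per column and $|S|$ per row. Its norm is at most $m\sqrt{C|S|}$. The same bound holds for columns outside $J_i$. For unit vectors $\xi,\eta$, the remaining entries contribute at most
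\[
\sum_i\|S_i\|\,\|1_{I_i}\eta\|_2\|1_{J_i}\xi\|_2\le\Bigl(\sum_i\|S_i\|^2\Bigr)^{1/2},
\]
by the Cauchy--Schwarz inequality and the disjointness of the rectangles.
\end{proof}

\begin{lemma}\label{ranks}
Let $V$ be finite and non-empty, and let $V_k=\{w\in V:\rk w=k\}$. Suppose that the ranks occurring in $V$ are at least $2$ and that no two of them are consecutive. Then
\[
\Phi(V)\le4(C+1)(1+\log|V|)\max_{V_k\ne\varnothing}\Phi(V_k).
\]
\end{lemma}

\begin{proof}
For $w\in V$, take $P_w$ from (H2) with $v=w$ and $k=\rk w-2$. Write $T_V=U+U'$, where $U\xi(x)$ is the sum of $\xi(xw)$ over those $w$ with $x\in P_w$. The adjoint of $U'$ has the same form, with $V^{-1}$ and the sets $(G\setminus P_w)w$. So it is enough to estimate $U$.

Let $\xi\ge0$ and fix $x$. Let $m_k$ be the number of $w\in V_k$ with $x\in P_w$, let $a_k$ be the sum of $\xi(xw)$ over these $w$, and put $m_{>k}=\sum_{l>k}m_l$. Summing over the $k$ with $m_k>0$, we have $\sum_km_k/(m_k+m_{>k})\le1+\log|V|$. Two applications of Cauchy--Schwarz give
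\begin{align*}
U\xi(x)^2&\le(1+\log|V|)\sum_k\Bigl(1+\frac{m_{>k}}{m_k}\Bigr)a_k^2\\
&\le(1+\log|V|)\sum_k\Bigl(T_{V_k}\xi(x)^2+m_{>k}\sum_{w\in V_k}\xi(xw)^2\Bigr).
\end{align*}
Now sum over $x$. In the last term, $\xi(y)^2$ is counted once for each pair $w,w'\in V$ with $\rk w<\rk w'$ and $yw^{-1}\in P_{w'}$. Since $yw^{-1}\in yB_{\rk w'-2}$, there are at most $C$ such $w$ for each $w'$. Therefore
\[
\|U\|^2\le(1+\log|V|)\Bigl(\sum_k\|V_k\|^2+C|V|\Bigr),
\]
and the lemma follows because $\Phi\ge1$.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{crit}
If $G$ has an admissible sequence, then for every $\theta\in(1/2,1)$ there is $C_0$ such that $\|V\|\le C_0|V|^\theta$ for all finite $V\subseteq G$. Consequently, $G$ has the Kunze--Stein property.
\end{theorem}

\begin{proof}
Put $\beta=2\theta-1$. Let $C_0\ge1$ be large, and let $V$ be a counterexample of least cardinality $N$. Since $\|V\|\le N$, we can make $N$ as large as we wish by the choice of $C_0$. Constants implied by $\lesssim$ will not depend on $C_0$ or $N$. Minimality gives, for non-empty $S\subseteq V$,
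\begin{align}
\Phi(S)&\le C_0^2|S|^\beta\quad\text{if }S\ne V,\label{up}\\
\|S\|&\ge\|V\|-\|V\setminus S\|\ge\theta C_0|S|N^{\theta-1}.\label{low}
\end{align}
We shall find a subset of $V$ that violates \eqref{low}. Set
\[
K=N^{\beta^2/16},\quad K_1=K^{3/\beta},\quad q=\lceil12/\beta^2\rceil,\quad t=3q+2,\quad\Lambda=K_1^{1/q}.
\]
Then $KK_1\le N^{\beta/4}$ and $\Lambda\le K^{\beta/4}$.

\smallskip\noindent\emph{Step 1: a family of centres.}
As long as at least $N/K$ points of $V$ remain, choose a cluster of least rank containing at least $N/K$ of them, and remove its points. This produces at most $K$ centres $z_j=(g_j,h_j)$. For $w\in V$, put $r(w)=\min_j\rk(g_j^{-1}wh_j^{-1})$. We claim that
\begin{equation}\label{whit}
\text{a cluster of rank $s$ has fewer than $N/K$ points $w\in V$ with $r(w)>s$.}
\end{equation}
Indeed, no point with $r(w)>s$ is removed before the process first chooses a rank greater than $s$, or stops. At that moment, no cluster of rank $s$ contains $N/K$ remaining points.

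At most $K|B_t|\le N/2$ points have $r(w)\le t$. So there is $W\subseteq V$, with $|W|\ge N/(2t+2)$, on which the values of $r$ exceed $t$ and are congruent modulo $t+1$.

\smallskip\noindent\emph{Step 2: cores.}
For each value $r$, start with $E=\{w\in W:r(w)=r\}$ and repeat the following. If some cluster $B(z,r-t)$ contains at least $N/K_1$ points of $E$, then, since $\Lambda^q=K_1$, there is $0\le i<q$ such that $s=r-t+3i$ satisfies
\[
|E\cap B(z,s+3)|\le\Lambda|E\cap B(z,s)|.
\]
Call $E\cap B(z,s)$ a \emph{core} of type $i$, and delete $B(z,s+3)$ from $E$. Note that $r-t\le s\le r-5$. The cores are disjoint. Each has at least $N/K_1$ points and, by \eqref{whit}, fewer than $N/K$. Let $E^*$ be the set of points of $W$ that are never deleted.

\smallskip\noindent\emph{Step 3: the case $|E^*|\ge|W|/2$.}
There are $j$ and $S\subseteq E^*$, with $|S|\gtrsim N/K$, such that $r(w)=\rk(g_j^{-1}wh_j^{-1})$ on $S$. Apply Lemma \ref{ranks} to $g_j^{-1}Sh_j^{-1}$. Then apply (H3) $t$ times, with $\eps=\beta^2/(16t)$. We obtain a non-empty $S'\subseteq S$ on which $r(w)$ has a constant value $r$, which lies in a cluster of rank $r-t$, and which satisfies $\Phi(S)\lesssim K(\log N)\Phi(S')$. The process of Step 2 has stopped, so $|S'|<N/K_1$. By \eqref{low} and \eqref{up},
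\[
C_0^2N^\beta K^{-1}\lesssim\Phi(S)\lesssim K(\log N)\,C_0^2N^\beta K^{-3}.
\]
This is impossible for large $N$.

\smallskip\noindent\emph{Step 4: the case $|E^*|<|W|/2$.}
The cores now have at least $|W|/(2\Lambda)$ points in all. So, for some $i$, the union $S$ of the cores of type $i$ has $|S|\gtrsim N/\Lambda$. We check that Lemma \ref{sep} applies to these cores. Take two of them, with data $(r,z,s)$ and $(r',z',s')$, where $r\le r'$ and hence $s\le s'$. Suppose that $z$ and $z'$ are $(s'+1)$-close.

If $r=r'$, then $s=s'$. By \eqref{close}, the later core would have been deleted when the earlier one was chosen.

If $r<r'$, then $s'\ge r'-t\ge r+1$. For some $j$, at least $N/(KK_1)>2C$ points of the first core lie in $B(z_j,r)$. They also lie in $B(z,r)$, so $z$ and $z_j$ are $(r+2)$-close by Lemma \ref{meet}. Hence $z'$ and $z_j$ are $(s'+2)$-close. By \eqref{close}, the second core lies in $B(z_j,s'+4)$. This gives $r'\le s'+4$, whereas $s'\le r'-5$.

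So Lemma \ref{sep} applies, with at most $K_1$ sets. By \eqref{low} and \eqref{up},
\[
C_0N^\theta\Lambda^{-1}\lesssim\|S\|\le C_0N^\theta K^{-\beta/2}+2K_1\sqrt{CN}.
\]
Thus $1\lesssim K^{-\beta/4}+N^{-\beta/4}$, which is again impossible for large $N$. The first assertion is proved.

\smallskip
Finally, let $p<2$ and choose $\theta$ with $p\theta<1$. If $\|f\|_p=1$, the set $\{|f|>\alpha\}$ has at most $\alpha^{-p}$ points and is empty for $\alpha\ge1$. So convolution by $f$ has norm at most $C_0\int_0^1\alpha^{-p\theta}\,d\alpha<\infty$.
\end{proof}

\section{Periodic quotients of hyperbolic groups}\label{s:burn}

\subsection{The approximating groups}

We write $|x-y|$ for distances and $\la x,y\ra_z=\frac12(|x-z|+|y-z|-|x-y|)$ for Gromov products. A space is $\delta$-hyperbolic if $\la x,z\ra_o\ge\min\{\la x,y\ra_o,\la y,z\ra_o\}-\delta$ for all points. Standard facts on thin polygons, projections and quasi-geodesics are used freely, see \cite[Section 2]{CS}. The next statement collects everything that we need from small cancellation theory. In it and afterwards, $O(1)$ denotes a quantity bounded in terms of $\delta$ and $\ell_0$ alone.

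\begin{theorem}[Delzant--Gromov, Coulon]\label{DGC}
There are constants $\delta\ge1$ and $\ell_0$ and a function $\kappa$ with the following property. Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group, let $\rho$ be sufficiently large, and let $\lambda_0>0$. For all sufficiently large odd $n$, there are $\lambda\in(0,\lambda_0]$, $\tau>0$, and groups $G_k$, $k\ge0$, acting properly and cocompactly by isometries on proper geodesic $\delta$-hyperbolic spaces $X_k$, such that:
\begin{enumerate}
\item[(P1)] $G_0=\Gamma$, and $X_0$ is a Cayley graph with edges of length at most $1$. We have $G_{k+1}=G_k/H_k$, where $H_k$ is generated by the $n$-th powers of the primitive hyperbolic elements $h\in G_k$ of translation length at most $\ell_0$. The direct limit of the $G_k$ is $\Gamma/\Gamma^n$.
\item[(P2)] Finite subgroups of $G_k$ have order dividing $n$, and elements of infinite order have stable translation length at least $\tau$. If $|x-y|\ge\kappa(d)$, the elements moving both $x$ and $y$ by at most $d$ generate a cyclic group.
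\item[(P3)] Each $h$ as in \textup{(P1)} preserves a \emph{cylinder} $Y\subseteq X_k$, which depends only on the fixed points of $h$ at infinity. The cylinder is at Hausdorff distance $O(1)$ from a geodesic line, its \emph{axis}, and $h$ moves its points by $O(1)$. Rescale $X_k$ by $\lambda$ and attach a hyperbolic cone of radius $\rho$ along every cylinder. The result $\dot X_k$ is a $\delta$-hyperbolic length space, and $X_{k+1}=\dot X_k/H_k$. Every point of $\dot X_k$ is within $\rho$ of $X_k$. The open cones are disjoint open sets, each with boundary in the closure of its base.
\item[(P4)] For $x,y\in X_k$, we have $|x-y|_{\dot X_k}\le\lambda|x-y|$. If $|x-y|_{\dot X_k}<2\rho$, then $\lambda|x-y|\le\pi\sinh(|x-y|_{\dot X_k}/2)$.
\item[(P5)] For $x\in X_k$, the quotient map $\zeta\colon\dot X_k\to X_{k+1}$ sends the ball of radius $\rho/20$ about $x$ isometrically onto the ball of radius $\rho/20$ about $\zeta(x)$.
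\end{enumerate}
\end{theorem}

This is the iteration of the induction step \cite[Proposition 10.1]{CS}, together with the description of the spaces given in its proof. It rests on the cone-off and small cancellation theorems of \cite{C14}, which contain (P3)--(P5). All elementary subgroups of $G_k$ are cyclic, see \cite[Section 4]{C18}. The last part of (P2) is therefore the Margulis lemma stated in \cite[Section 2]{CS}, with $\nu\le1$ and with the uniform bound on the invariant $A(G_k,X_k)$ that the induction preserves. The small cancellation theorem holds for every large $\rho$ with the same constants, and that bound does not involve $\rho$. So enlarging $\rho$ only enlarges the least admissible $n$; compare \cite[Appendix A]{CSe}.

We fix the constants in the following order. First,
\[
\omega=100\delta,\qquad R=\pi\sinh(3\omega/2),\qquad L_*=7R.
\]
Next, $L_1$ is large in terms of $L_*$, $\delta$, $\ell_0$ and $\kappa$, and $D=\pi\sinh(L_1/2)$. The proof of Lemma \ref{branch} will give a number $L_3\ge L_1$ that depends only on $L_1$ and $\delta$. We take $\rho\ge100L_3$, and then $n$ so large that $\lambda\le1/(100\rho)$. Finally, $L_2=D/\lambda$, so that $L_3\le L_2$. From now on, constants called $C$ may depend on $\Gamma$ and $n$, but never on $k$.

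Let $G=\Gamma/\Gamma^n$. Write $\bar g$ for the image in $G$ of $g\in G_k$, and $N_k$ for the kernel of $G_k\to G$. Let $o$ denote a vertex of $X_0$, and also its images in all the $X_k$. The map $\zeta\colon X_k\to X_{k+1}$ is equivariant and $\lambda$-Lipschitz. By induction, every point of $X_k$ is within $2\rho$ of the orbit of $o$. Put $|g|=|go-o|$ for $g\in G_k$. For $w\in G$, define
\[
|w|_k=\min\{|g|:g\in G_k,\ \bar g=w\},\qquad B_{k,L}=\{w:|w|_k\le L\},\qquad B_k=B_{k,L_1}.
\]
The functions $|\cdot|_k$ are symmetric and subadditive, and $|w|_{k+1}\le\lambda|w|_k$. The sets $B_k$ are finite by properness, and (H1) follows. Using (P4) and (P5), we also get
\begin{equation}\label{levels}
B_k\subseteq B_{k+1,1}\qquad\text{and}\qquad B_{k+1}\subseteq B_{k,L_2}.
\end{equation}

\subsection{Extreme points of finite sets}

A non-empty set $E\subseteq X_k$ is \emph{$L$-branching} if every $z\in E$ has three \emph{successors} in $E$, at distances from $z$ in $[L/2,2L]$, whose pairwise Gromov products at $z$ are at most $L/100$.

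\begin{lemma}\label{branch}
Let $L\in[L_1,L_2]$. If $E\subseteq X_k$ is $L$-branching, then $E$ is unbounded and $\zeta(E)\subseteq X_{k+1}$ is $L_3$-branching.
\end{lemma}

\begin{proof}
Say that a point is \emph{near} an axis if it is within $L/10$ of it. Two points at distance at least $L/2$ are near at most one common axis. Otherwise two axes would be $O(1)$-close along a segment of length $L/4$. The two corresponding elements would move the ends of this segment by $O(1)$. By (P2) they would generate a cyclic group, and so have the same cylinder.

Let $z_0\in E$ and let $z_1$ be any of its successors. We extend these to a ray $(z_i)$, where $z_{i+1}$ is a successor of $z_i$, so that for $i\ge1$:
\begin{enumerate}
\item[(a)] $\la z_{i-1},z_{i+1}\ra_{z_i}\le L/100+\delta$;
\item[(b)] the points $z_{i-1},z_i,z_{i+1}$ are not all near one axis.
\end{enumerate}
By hyperbolicity, at least two successors $z',z''$ of $z_i$ satisfy (a). If both failed (b), then $z_{i-1},z',z''$ would all be near the same axis. Name these points $x,y,x'$ so that the projection of $y$ on the axis lies between the other two projections. Then $\la x,x'\ra_y\le3L/10$. But
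\[
\la x,x'\ra_y\ge|y-z_i|-\la x,y\ra_{z_i}-\la x',y\ra_{z_i}\ge L/2-L/50-2\delta,
\]
a contradiction. So the ray exists.

We get three rays from $z_0$. Any two of them form a sequence $(z_i)_{i\in\mathbb Z}$ that satisfies (a) for all $i$ and has no five consecutive points near one axis. Let $a<0<b$, and let $\gamma$ be a geodesic from $z_a$ to $z_b$. By the standard estimate for broken geodesics, $|z_i-z_j|\ge|i-j|L/3$, and each $z_i$ with $a\le i\le b$ is within $L/50$ of $\gamma$. In particular, $E$ is unbounded.

The nearest point projection to $\gamma$ of any cylinder has diameter at most $21L$. Otherwise a subsegment of $\gamma$ of length $20L$ would be $O(1)$-close to the axis. The projections of $z_a,\dots,z_b$ on $\gamma$ run from one end to the other in steps of at most $3L$. So five consecutive ones would lie in this subsegment, and the corresponding five points would be near the axis.

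Let $x,y\in\gamma$, and join them in $\dot X_k$ by a path of length at most $|x-y|_{\dot X_k}+1$. Cut this path into at most $|x-y|_{\dot X_k}+2$ pieces. Each piece consists of a path of length at most $1$ with ends in $X_k$, possibly followed by an excursion into one cone. Project the cut points to $\gamma$. By (P4), the previous paragraph and the inequality $\lambda L\le D$, we obtain
\[
|x-y|_{\dot X_k}\le\lambda|x-y|\le(21D+2)\bigl(|x-y|_{\dot X_k}+2\bigr).
\]
So $\gamma$ is a quasi-geodesic of $\dot X_k$ with constants depending only on $D$. In $\dot X_k$, the point $z_0$ is within $D$ of $\gamma$. By stability of quasi-geodesics, $\la z_a,z_b\ra_{z_0}\le Q$ in $\dot X_k$, where $Q$ depends only on $D$ and $\delta$. The three rays are also unbounded in $\dot X_k$.

Put $L_3=\max\{L_1,100Q,2D\}$. On each ray take the first point at $\dot X_k$-distance at least $L_3/2$ from $z_0$. Steps have length at most $2D$ in $\dot X_k$, so this distance is at most $2L_3$. By (P5), the images of these three points are successors of $\zeta(z_0)$.
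\end{proof}

An \emph{$L$-direction} is a subset of $G_k$ any two elements $g,g'$ of which satisfy $\la go,g'o\ra_o\ge L/100-\delta$.

\begin{lemma}\label{order}
Let $F\subseteq G$ be finite, let $k\ge0$ and let $L\in[L_1,L_2]$. There is a linear order $\prec$ on $F$ such that, for every $x\in F$, the set
\[
\{g\in G_k:\ L/2\le|g|\le2L,\ x\bar g\in F,\ x\bar g\succeq x\}
\]
is a union of two $L$-directions, possibly empty.
\end{lemma}

\begin{proof}
By induction on $|F|$, it is enough to find a suitable first element of a non-empty $F$. Suppose that there is none. For each $x\in F$ there are then three elements $g_{x,i}\in G_k$ with lengths in $[L/2,2L]$, with $x\bar g_{x,i}\in F$, and such that the points $g_{x,i}o$ have pairwise Gromov products at $o$ at most $L/100$. Indeed, a maximal family of this kind with at most two members would give two $L$-directions, by hyperbolicity.

Choose a set $\tilde F\subseteq G_k$ of lifts $\tilde x$ of the points of $F$. Each $\tilde xg_{x,i}$ has the form $\nu\tilde y$ with $\nu\in N_k$ and $\tilde y\in\tilde F$. These finitely many $\nu$ lie in the kernel $H$ of $G_k\to G_j$ for some $j>k$. So $H\tilde Fo$ is $L$-branching in $X_k$. By repeated use of Lemma \ref{branch}, its image in $X_j$ is unbounded. But that image is finite.
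\end{proof}

\begin{proposition}\label{H2}
The sequence $(B_k)$ satisfies \textup{(H2)}.
\end{proposition}

\begin{proof}
Let $v\notin B_{k+1}$, and let $j\ge k+1$ be the largest integer with $v\notin B_j$. By \eqref{levels}, $L=|v|_j$ lies in $(L_1,L_2]$ and $B_k\subseteq B_{j,1}$. Choose $g\in G_j$ with $\bar g=v$ and $|g|=L$.

Let $F_0\subseteq G$ be finite. Order $F_0\cup F_0v$ by Lemma \ref{order}, applied with $j$ and $L$, and put $P=\{x\in F_0:x\prec xv\}$. Suppose that $P\cap yB_k$ is non-empty, with first element $x_0$. Each of its elements is $x_0\bar b$ for some $b\in G_j$ with $|b|\le2$, and $x_0\bar b\bar g\succ x_0$. So the elements $bg$ lie in two $L$-directions.

Let $z$ be the point of a geodesic $[o,go]$ at distance $L/200$ from $o$. Then $|bz-o|\le L/200+2$ and $\la bz,bgo\ra_o\ge L/200-2$. If $bg$ and $b'g$ lie in one direction, hyperbolicity gives $\la bz,b'z\ra_o\ge L/200-2-2\delta$, and so $|bz-b'z|\le12\delta$. Thus $b^{-1}b'$ moves both $o$ and $z$ by at most $12\delta$. Since $L/200\ge\kappa(12\delta)$, (P2) leaves at most $\max\{n,1+24\delta/\tau\}$ possibilities for $b^{-1}b'$. Hence
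\[
|P\cap yB_k|\le C:=2\max\{n,1+24\delta/\tau\}.
\]
Every $x\in(F_0\setminus P)v$ satisfies $x\prec xv^{-1}$, so the same argument with $g^{-1}$ gives the same bound for $(F_0\setminus P)v$. Letting $F_0$ increase to $G$ and using the compactness of $\{0,1\}^G$, we obtain the required set.
\end{proof}

\subsection{Cutting long elements}

To prove (H3), we cut each long element in such a way that elements in one direction are cut at almost the same few places. A \emph{segment} $\sigma$ is a geodesic of length $L_*$ in some $X_k$, with initial point $\sigma_-$ and terminal point $\sigma_+$. A \emph{beam} is a family of segments in $X_k$ whose initial points form a set of diameter at most $\omega$, and whose terminal points do too. The \emph{$k$-diameter} of a subset of $G$ is its diameter for the pseudometric $|x^{-1}y|_k$.

\begin{lemma}\label{cut}
For each integer $u\ge0$ there is $C_u$ such that, for every $k$, one can assign to each segment $\sigma$ in $X_k$ a set $M_u(\sigma)\subseteq G$ with these properties.
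\begin{enumerate}
\item[(i)] $M_u(\nu\sigma)=M_u(\sigma)$ for all $\nu\in N_k$.
\item[(ii)] The union of the $M_u(\sigma)$ over a beam is covered by $C_u$ sets of $k$-diameter at most $5\rho\lambda^u$.
\item[(iii)] There is $a\in G_k$ with $\bar a\in M_u(\sigma)$ and $|ao-\sigma_-|\le5\rho$.
\item[(iv)] If $u\ge1$, then for every $g\in G_k$ there is $a\in G_k$ with $\bar a\in M_u(\sigma)$ and $|ao-go|\le\max_\pm|\sigma_\pm-go|+3R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u=0$, take $M_0(\sigma)=\{\bar a:|ao-\sigma_-|\le2\rho\}$. For $u\ge1$, (iii) follows from (iv) by choosing $go$ within $2\rho$ of $\sigma_-$. For $u\ge1$ and $k=0$, take $M_u(\sigma)=\{\bar a:|ao-\sigma_-|\le1\}$; the union over a beam then has bounded cardinality.

Now let $u,k\ge1$, and suppose that $M_{u-1}$ has been defined. Call a point of $X_k$ \emph{deep} if no point of $\zeta(X_{k-1})$ is within $\omega$ of it. A deep point lies in the image of an open cone, which we also call a cone. Two deep points at distance at most $\omega$ lie in the same cone, since a geodesic between them avoids $\zeta(X_{k-1})$.

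\smallskip\noindent\emph{Segments with a deep endpoint.}
Consider a cone with base $Y$, and let $h$ be as in (P3). The cylinder $Y$ is within $O(1)$ of an orbit of $\la h\ra$, and $h^n\in H_{k-1}$. Hence there are $a_1,\dots,a_n\in G_k$ such that every point of $\zeta(Y)$ is within $\lambda(O(1)+2\rho)\le1$ of some $a_io$. Make this choice for one cone in each $N_k$-orbit, and transport it to the others by elements of $N_k$. The set $\{\bar a_1,\dots,\bar a_n\}$ then depends only on the $N_k$-orbit of the cone. A path can leave a cone only through the closure of its base. So, for $z$ in the cone and $g\in G_k$,
\[
\min_i|a_io-go|\le|z-go|+1.
\]
Let $M_u(\sigma)$ be the union of these sets over the cones containing a deep endpoint of $\sigma$. Then (i) and (iv) hold, and such segments contribute at most $2n$ elements to the union over a beam.

\smallskip\noindent\emph{Segments with no deep endpoint.}
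Consider all pairs $p,q\in X_{k-1}$ with
\[
|\zeta(p)-\sigma_-|\le\omega,\qquad|\zeta(q)-\sigma_+|\le\omega,\qquad|p-q|_{\dot X_{k-1}}\le L_*+2\omega .
\]
Such pairs exist by (P5), and they satisfy $\lambda|p-q|\ge L_*-2\omega\ge5R$. On any geodesic $[p,q]$ in $X_{k-1}$, take the segment $\sigma'$ that starts at distance $2R/\lambda$ from $p$. It stays at distance at least $2R/\lambda$ from both $p$ and $q$. Call every such $\sigma'$ a \emph{child} of $\sigma$, and let $M_u(\sigma)$ be the union of $M_{u-1}(\sigma')$ over all children.

Property (i) is inherited. By (iii) for a child, some $a\in G_k$ with $\bar a\in M_u(\sigma)$ satisfies $|ao-\sigma_-|\le5\rho\lambda+2R+\omega\le3R$. This gives (iv).

For (ii), fix one pair $(p_0,q_0)$ belonging to a segment of the beam, and let $(p,q)$ be any other such pair. Translation by $H_{k-1}$ does not change $M_{u-1}$. So, by (P5), we may assume that $|p-p_0|_{\dot X_{k-1}}\le3\omega$. Then $q$ and $q_0$ lie in the ball of (P5) about $p_0$, and therefore $|q-q_0|_{\dot X_{k-1}}\le3\omega$ as well. By (P4), both $|p-p_0|$ and $|q-q_0|$ are at most $R/\lambda$.

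Geodesic quadrilaterals are $8\delta$-slim. So the endpoints of the child on $[p,q]$ are within $8\delta$ of a fixed geodesic $[p_0,q_0]$. They are also within $4R/\lambda$ of $p_0$. Assign to each endpoint a point of $[p_0,q_0]$ within $8\delta+1$ of it and at integer distance from $p_0$. This sorts the translated children into at most $(5R/\lambda+1)^2$ beams in $X_{k-1}$. Now (ii) follows from (ii) for $u-1$, since $|\cdot|_k\le\lambda|\cdot|_{k-1}$.
\end{proof}

\begin{proposition}\label{H3}
The sequence $(B_k)$ satisfies \textup{(H3)}.
\end{proposition}

\begin{proof}
Fix an integer $j\ge1$ and $L\in(L_1,L_2]$, and let $V\subseteq B_{k,L}$ be non-empty. Let $\Phi^*$ be the maximum of $\Phi$ over the non-empty subsets of $V$ that lie in a two-sided translate of $B_{k,L-1}$. We claim that
\begin{equation}\label{step}
\Phi(V)\le C'|V|^{1/j}\,\Phi^*,
\end{equation}
where $C'$ does not depend on $k$, $L$ or $V$. By \eqref{levels}, at most $L_2$ applications of \eqref{step} take us from $B_{k+1}$ to a translate of $B_k$. Since $j$ is arbitrary, (H3) will follow.

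The set $V\cap B_{k,L-1}$ has squared norm at most $|V|\Phi^*$. So we may assume that $L-1<|w|_k\le L$ on $V$. For $w\in V$, choose a shortest lift $\tilde w\in G_k$. Let $\sigma_w$ be the segment of a geodesic $[o,\tilde wo]$ between distances $L_*$ and $2L_*$ from $o$. Fix $u\ge1$ with $5\rho\lambda^u\le1/j$. By Lemma \ref{cut}(iv), there is $c(w)\in M_u(\sigma_w)$ with
\begin{equation}\label{short}
|c(w)^{-1}w|_k\le L-L_*+3R\le L-2 .
\end{equation}
Give $V$ the pseudometric $d(w,w')=|c(w)^{-1}c(w')|_k$. Since $L/100-\delta\ge2L_*$, the segments $\sigma_w$ with $\tilde w$ in one $L$-direction form a beam. By Lemma \ref{cut}(ii), these $w$ are covered by $C_u$ sets of $d$-diameter at most $1/j$.

We now cover $V$ by region growing. Start with $E=V$. While $E\neq\varnothing$, pick $w_0\in E$ and put $E_i=\{w\in E:d(w,w_0)\le i/j\}$. There is $0\le i<j$ with $|E_{i+1}|\le|V|^{1/j}|E_i|$. Record $Z=E_{i+1}$ and delete $E_i$ from $E$. The recorded sets have three properties.
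\begin{itemize}
\item $\sum_Z|Z|\le|V|^{1+1/j}$, because the deleted sets are disjoint.
\item Every subset of $V$ of $d$-diameter at most $1/j$ lies in some $Z$, namely the one recorded when that subset first loses a point.
\item Every $Z$ lies in $c(w_0)B_{k,L-1}$, by \eqref{short}. So $\Phi(Z)\le\Phi^*$.
\end{itemize}

Let $F\subseteq G$ be finite, ordered by Lemma \ref{order} with $k$ and $L$. Write the compression of $T_V$ to $\ell^2(F)$ as $U+U'$, where $U$ consists of the entries $(x,xw)$ with $x\prec xw$. In each row of $U$, the lifts $\tilde w$ lie in two $L$-directions. So the elements $w$ of that row lie in at most $2C_u$ of the sets $Z$. For $\xi\ge0$, Cauchy--Schwarz gives $U\xi(x)^2\le2C_u\sum_ZT_Z\xi(x)^2$. Hence
\[
\|U\|^2\le2C_u\sum_Z\|Z\|^2\le2C_u|V|^{1+1/j}\Phi^* .
\]
The adjoint of $U'$ has the same form with $V^{-1}$ in place of $V$, and so obeys the same bound. Taking the supremum over $F$ proves \eqref{step}.
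\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We have checked (H1), and Propositions \ref{H2} and \ref{H3} give (H2) and (H3). Apply Theorem \ref{crit}.
\end{proof}

\section{The Fourier algebra}\label{s:fourier}

For a discrete group $G$ and $1<p<\infty$, the Herz algebra $A_p(G)$ consists of the functions
\[
u(x)=\sum_i\la\delta_x*\xi_i,\eta_i\ra\qquad\text{with}\quad\sum_i\|\xi_i\|_p\|\eta_i\|_{p'}<\infty .
\]
Its norm is the infimum of these sums, and its product is pointwise. The Fourier algebra is $A(G)=A_2(G)$, the predual of the group von Neumann algebra.

\begin{proof}[Proof of Theorem \ref{A}]
If $G$ is not discrete, $A(G)$ is isometrically enAr by \cite[Corollary 5.5]{FG}. If $G$ is countable and discrete, the finitely supported functions are dense in $A(G)$. So $A(G)$ is separable and its multiplication operators are compact. It contains all point masses, so its annihilator is zero. Theorem \ref{dich} applies.
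\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Consider first $A(G)$. By Theorem \ref{B}, $|\la f*\xi,\eta\ra|\le C\|f\|_{4/3}\|\xi\|_2\|\eta\|_2$. By duality, $\|u\|_4\le C\|u\|_{A(G)}$. Moreover,
\[
\|uv\|_{A(G)}\le\|uv\|_2\le\|u\|_4\|v\|_4\qquad(u,v\in A(G)).
\]
For $T\in A(G)^*$, the map $u\mapsto Tu$ from $A(G)$ to $A(G)^*$ is therefore bounded for the $\ell^4$-norm. So it factors through the reflexive space $\ell^4(G)$, and it is weakly compact. Thus $\W(A(G))=A(G)^*$.

For general $p$, put $P=\max\{p,p'\}$. Interpolating Theorem \ref{B} with $\ell^1*\ell^1\subseteq\ell^1$ or with $\ell^1*\ell^\infty\subseteq\ell^\infty$ gives $\ell^s*\ell^p\subseteq\ell^p$ for $1\le s<P'$. Taking $s=(2P)'$ gives $\|u\|_{2P}\le C\|u\|_{A_p(G)}$. Taking $\xi$ or $\eta$ equal to $\delta_e$ in the definition shows that $\|u\|_{A_p(G)}\le\|u\|_P$. The previous argument now applies with $\ell^{2P}(G)$ in place of $\ell^4(G)$.
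\end{proof}

So both alternatives in Theorem \ref{A} occur among infinite finitely generated groups. We end with a combinatorial consequence.

\begin{corollary}
Let $G$ be as in Theorem \ref{B}. For every $\eps\in(0,1)$ there is $c>0$ such that, for all $m$ and all finite sets $V_1,\dots,V_m\subseteq G$,
\[
|V_1\cdots V_m|\ge c^m\bigl(|V_1|\cdots|V_m|\bigr)^{1-\eps}.
\]
\end{corollary}

\begin{proof}
Put $\theta=(1+\eps)/2$ and $f=1_{V_1}*\dots*1_{V_m}$. By Theorem \ref{crit}, $\|f\|_2\le C_0^m\prod_i|V_i|^\theta$. On the other hand, $\prod_i|V_i|=\|f\|_1\le|V_1\cdots V_m|^{1/2}\|f\|_2$.
\end{proof}

Coulon and Steenbock obtain the exponent $\lfloor(m+1)/2\rfloor$ for the $m$-th power of a set, with a constant independent of $n$; our constant depends on $n$. They ask \cite[Section 1.1]{CS}, following Button, whether a group that is not virtually nilpotent can satisfy $|V^3|\ge c|V|^{2+\eps}$ for all finite $V$ outside virtually nilpotent subgroups. The corollary shows that it can.

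\begin{remark}
We do not characterize the discrete groups whose Fourier algebra is Arens regular, and our method does not cover even exponents. For uncountable discrete groups, Theorem \ref{dich} gives a copy of $\ell^\infty$ in the quotient whenever $A(G)$ is not Arens regular, but it does not give a copy of $A(G)^*$.
\end{remark}

\end{document}
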